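\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\pf{{\noindent{\bf Proof.\hspace{2mm}}}}
\def\qed{{\hspace{2mm}{\small $\diamondsuit$}}}
\def\Vol{{\rm Vol}}
\def\vol{{\rm vol}}
\def\Area{{\rm Area}}
\def\tr{{\rm tr}}

\begin{document}

\title{Hyperbolic Volume And The Culler-Shalen Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Culler-Shalen norm of a hyperbolic knot manifold bounds its volume, provided that the canonical curve contains a character of non-positive volume. We also show that only finitely many $A$-polynomials have a given Newton polygon, and that only finitely many hyperbolic knot manifolds have two non-dihedral finite fillings at distance three.
\end{abstract}

Throughout, $M$ is a {\it hyperbolic knot manifold}: a compact, connected, orientable $3$-manifold with torus boundary whose interior has a complete hyperbolic structure of finite volume. We identify slopes with primitive elements of $H_1(\partial M)$, up to sign, and write $M(\alpha)$ for Dehn filling and $\Delta(\alpha,\beta)$ for distance. Let $\chi_0$ be the character of a lift of the holonomy to $SL_2(\mathbb C)$. The component $X_0$ of the character variety which contains $\chi_0$ is a curve, called the {\it canonical curve}. For $\gamma\in H_1(\partial M)$, let $\|\gamma\|$ be the degree on $X_0$ of the function $f_\gamma(\chi)=\chi(\gamma)^2-4$. This extends to a norm on $H_1(\partial M;\mathbb R)$, the {\it Culler-Shalen norm} \cite{CGLS}. The norm and its variants lie behind the following sharp estimates:
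\begin{itemize}
\item $\Delta(\alpha,\beta)\leq 1$ for two cyclic fillings \cite{CGLS};
\item $\Delta(\alpha,\beta)\leq 2$ for a cyclic filling and a finite filling \cite{BZ1};
\item $\Delta(\alpha,\beta)\leq 3$ for two finite fillings \cite{BZ2};
\item $\Delta(\alpha,\beta)\leq 1$ for a reducible filling and a finite filling \cite{BCSZ}, \cite{BGZ}.
\end{itemize}
Arguments of this kind often confine the norm to a short list of possibilities. To confine the manifold as well, one needs to know that a small norm forces $M$ to be geometrically small. This paper proves such a statement.

Every character $\chi$ has a {\it volume} $\vol(\chi)$, and $\vol(\chi_0)=\Vol(M)$ for the appropriate orientation of $M$.

\begin{thm}\label{main}
Let $\alpha$ and $\beta$ be distinct slopes on the boundary of a hyperbolic knot manifold $M$. Then for all $\chi,\chi'\in X_0$,
$$|\vol(\chi)-\vol(\chi')|\;\leq\; 2\sqrt{\pi}\;\frac{\|\alpha\|\,\|\beta\|}{\Delta(\alpha,\beta)}.$$
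In particular, if $X_0$ contains a character of non-positive volume, then
$$\Delta(\alpha,\beta)\,\Vol(M)\;\leq\; 2\sqrt{\pi}\;\|\alpha\|\,\|\beta\|.$$
\end{thm}

The hypothesis of the second assertion holds if $X_0$ contains $\bar\chi_0$, a real character, or a reducible character. It therefore holds whenever $X_0$ is the only component containing irreducible characters. It also holds whenever $M$ has two non-Haken Seifert fillings, for instance two finite fillings, at distance at least $2$ (Lemma \ref{jump}). Chinburg, Reid and Stover \cite{CRS} conjecture that for every hyperbolic knot in $S^3$ the curve $X_0$ contains $SU(2)$-characters, which are real. We do not know how to verify the hypothesis for all knots. In general, the boundary holonomy along $X_0$ does not determine $\Vol(M)$, as the strongly isolated cusps of \cite{NR} show.

The estimate has the right order of growth. Let $M_n$ be the $n$-fold cyclic cover of the figure-eight knot exterior $M_1$. The canonical curve of $M_n$ is obtained from that of $M_1$ by restriction, so it contains $\bar\chi_0$. On $\partial M_1$ we have $\|\mu\|=4$ and $\|\lambda\|=16$, so the basis $n\mu,\lambda$ of $H_1(\partial M_n)$ has norms at most $4n$ and $16$. The volume of $M_n$ is $n\Vol(M_1)$. We make no claim that the constant $2\sqrt\pi$ is best possible.

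\begin{cor}\label{diam}
Let $M$ be the exterior of a hyperbolic knot in $S^3$ whose meridian $\mu$ is not a boundary slope, and let $D$ be the difference between its largest and smallest boundary slopes. If $X_0$ contains a character of non-positive volume, then $\Vol(M)\leq \sqrt{\pi}\,\|\mu\|^2D$.
\end{cor}

The same argument bounds the coefficients of the $A$-polynomial of \cite{CCGLS}, and here no extra hypothesis is needed. Write ${\cal N}(P)$ for the Newton polygon of a two-variable polynomial $P$, and ${\rm m}(P)$ for its {\it logarithmic Mahler measure}, the mean of $\log|P|$ over the unit torus.

\begin{thm}\label{mahler}
Let $P$ be a factor over $\mathbb Z$ of the $A$-polynomial of a compact, orientable, irreducible $3$-manifold with torus boundary. Then
$${\rm m}(P)\;\leq\;\frac{4}{\sqrt{\pi}}\;\Area({\cal N}(P)).$$
Hence, for each $d$, only finitely many such polynomials have degree at most $d$.
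\end{thm}

This gives two finiteness theorems for manifolds. The second concerns the extreme case of the third estimate listed above.

\begin{thm}\label{knots}
Consider the hyperbolic knots in $S^3$ whose canonical curve contains $\bar\chi_0$, a real character, or a reducible character. For each $d$, only finitely many of them have an $A$-polynomial of degree at most $d$.
\end{thm}

\begin{thm}\label{finite}
Only finitely many hyperbolic knot manifolds have slopes $\alpha,\beta$ with $\Delta(\alpha,\beta)=3$ such that each of $\pi_1(M(\alpha))$ and $\pi_1(M(\beta))$ is finite of tetrahedral, octahedral or icosahedral type.
\end{thm}

\noindent Cyclic fillings cannot occur in such a pair, by \cite{BZ1}. Our argument does not cover fillings of dihedral type, including the quaternionic ones.

The closest earlier work relates volume to Mahler measure. Boyd \cite{Bo} computed Mahler measures of $A$-polynomials in terms of volumes. Guilloux and March\'e \cite{GM} showed that the Mahler measure bounds the variation of the volume function, and studied finiteness questions for curves of small genus. We know of no earlier upper bound for either quantity in terms of the Newton polygon. Ichihara \cite{Ic} has compared the Culler-Shalen norm with Euclidean length on a cusp torus. Lemma \ref{area} below is a form of the amoeba area bound of Passare and Rullg\aa rd \cite{PR}; see also \cite{MR}. The volume function satisfies an equation of the type studied by Wente, and our use of its level sets is in the spirit of \cite{To}.

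All of the theorems rest on one inequality for Riemann surfaces. For non-zero meromorphic functions $x$ and $y$, put
$$\eta(x,y)=\log|x|\;d\arg y-\log|y|\;d\arg x .$$
This form is antisymmetric in $x$ and $y$, and takes products in either variable to sums.

\begin{prop}\label{key}
Let $x,y$ be non-zero meromorphic functions of degrees $d,d'\geq 0$ on a compact connected Riemann surface $C$, and let $S$ be the set of their zeros and poles. Suppose that $\eta(x,y)=dV$ on $C\setminus S$. Let $n(t)$ be the number of points of $C\setminus S$ at which $V=t$ and $|x|=1<|y|$. Then $V$ extends continuously to $C$, and
$$\max V-\min V\;\leq\;\int_{\mathbb R} n(t)\,dt\;\leq\;4\sqrt{\pi}\,dd' .$$
\end{prop}

The idea is to look at the image of a level set of $V$ under $(\log|x|,\log|y|)$. This image winds monotonically about the origin. An area estimate keeps it from lying far from the origin. A degree estimate keeps it from lying close to the origin for a long interval of levels.

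\section{The proof of Proposition \ref{key}}

Suppose first that $x$ is constant. Then $\eta=\log|x|\,d\arg y$, and this form is exact only if $|x|=1$ or $y$ is constant. In either case $V$ is constant and there is nothing to prove. The same applies if $y$ is constant, so we assume that $d,d'>0$.

Define harmonic functions on $C\setminus S$ by
$$a=\sqrt{d'/d}\;\log|x|,\qquad b=\sqrt{d/d'}\;\log|y|,$$
and put $\sigma=a\,db-b\,da$. Since $d\arg x=*\,d\log|x|$, and similarly for $y$, we have
$$dV=*\sigma,\qquad d\sigma=2\,da\wedge db.$$
Where $(a,b)\neq(0,0)$, write $a+ib=\rho e^{i\varphi}$, so that $\sigma=\rho^2d\varphi$. We fix a conformal metric on $C$. The integrals below do not depend on it.

Near $s\in S$, in a local coordinate of modulus $r$, we have
$$a=k_s\log r+a_0,\qquad b=l_s\log r+b_0,$$
where $a_0$ and $b_0$ are harmonic across $s$. A function of degree $d$ has $d$ zeros and $d$ poles, so $\sum|k_s|=\sum|l_s|=2\sqrt{dd'}$. Hence
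\begin{equation}\label{perim}
\sum_{s\in S}\sqrt{k_s^2+l_s^2}\;\leq\;4\sqrt{dd'} .
\end{equation}

\begin{lemma}\label{local}
Near each $s\in S$ we have $|\sigma|=O(|\log r|)$. Consequently $V$ extends continuously to $C$, and the integral of $\sigma$ around a small circle about $s$ tends to zero with the radius.
\end{lemma}

\pf Expanding gives
$$\sigma=(l_sa_0-k_sb_0)\,d\log r+(\log r)(k_s\,db_0-l_s\,da_0)+a_0\,db_0-b_0\,da_0 .$$
As the radius tends to zero, the integral of $*\sigma$ around a circle about $s$ tends to $2\pi(l_sa_0-k_sb_0)(s)$. Since $*\sigma$ is exact, this number is zero. The first term of $\sigma$ is therefore bounded, and the lemma follows. \qed

\begin{lemma}\label{area}
$\displaystyle\int_{C\setminus S}|da\wedge db|\leq 2\pi^2dd'$.
\end{lemma}

\pf The map $(x,y)$ sends $C$ with some degree $e\geq1$ onto an irreducible curve $E\subset\mathbb P^1\times\mathbb P^1$. The two projections of $E$ have degrees $d/e$ and $d'/e$. Consider
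$$\Theta=(\arg x,\arg y):C\setminus S\longrightarrow(\mathbb R/\pi\mathbb Z)^2 .$$
It pulls the area form back to $*\,d\log|x|\wedge*\,d\log|y|=da\wedge db$. The target has area $\pi^2$, so by the area formula it suffices to show that almost every fibre of $\Theta$ has at most $2dd'$ points.

Take a regular value whose fibre contains no point lying over a singular point of $E$. After multiplying $x$ and $y$ by constants of modulus one, we may suppose that this value is $(0,0)$. Each point of the fibre lies over a smooth point of $E$ in $\mathbb R^2$ at which $E$ is transverse to $\mathbb R^2$. The tangent line of $E$ there is not real, so this is an isolated point of the intersection of $E$ with its complex conjugate $\bar E$. There are at most $E\cdot\bar E=2dd'/e^2$ such points, and each has at most $e$ preimages in $C$. \qed

\begin{lemma}\label{length}
$\displaystyle\int_{\{\rho>0\}}\rho\,|\nabla\varphi|^2\leq 8\pi\sqrt{dd'}$.
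\end{lemma}

\pf For $\epsilon>0$ let $\rho_\epsilon=\sqrt{a^2+b^2+\epsilon^2}$. This is a smooth convex function of the harmonic functions $a$ and $b$, so its Laplacian is non-negative. We compute the flux of $\nabla\rho_\epsilon$ into the punctures, and use (\ref{perim}), to get
$$\int_{C\setminus S}\nabla^2\rho_\epsilon=2\pi\sum_{s\in S}\sqrt{k_s^2+l_s^2}\;\leq\;8\pi\sqrt{dd'} .$$
Where $\rho>0$, the function $\nabla^2\rho_\epsilon$ converges to $\nabla^2\rho=\rho|\nabla\varphi|^2$ as $\epsilon\to0$. Now apply Fatou's lemma. \qed

\medskip
We can now prove the proposition. Call $t\in(\min V,\max V)$ {\it good} if it is a regular value of $V$ on $C\setminus S$ and does not lie in $V(S)$. Almost every $t$ in this interval is good. For good $t$, the level set $\Gamma_t=V^{-1}(t)$ is a non-empty closed $1$-manifold in $C\setminus S$. We orient it as the boundary of $\{V>t\}$.

Since $\sigma=-*dV$, the form $\sigma=\rho^2d\varphi$ is strictly positive along $\Gamma_t$. Thus $\rho>0$ on $\Gamma_t$, and $\varphi$ increases strictly around each component. The points of $\Gamma_t$ counted by $n(t)$ are those where $\varphi\equiv\pi/2$ modulo $2\pi$. Hence
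\begin{equation}\label{wind}
\int_{\Gamma_t}d\varphi=2\pi n(t)\qquad\mbox{and}\qquad n(t)\geq1 .
\end{equation}
This proves the first inequality of the proposition.

By Lemma \ref{local}, the punctures contribute nothing to Stokes' theorem for $\sigma$. Applying that theorem to both $\{V>t\}$ and $\{V<t\}$, and using Lemma \ref{area}, we find that
\begin{equation}\label{far}
\int_{\Gamma_t}\rho^2d\varphi=\int_{\{V>t\}}da\wedge db-\int_{\{V<t\}}da\wedge db\;\leq\;2\pi^2dd' .
\end{equation}
Next, $|\nabla V|=\rho^2|\nabla\varphi|$, and $\nabla\varphi$ is tangent to $\Gamma_t$. The coarea formula and Lemma \ref{length} therefore give
\begin{equation}\label{near}
\int\Big(\int_{\Gamma_t}\frac{d\varphi}{\rho}\Big)dt\;\leq\;\int_{\{\rho>0\}}\rho\,|\nabla\varphi|^2\;\leq\;8\pi\sqrt{dd'} .
\end{equation}
Write $1=(\rho^2)^{1/3}(\rho^{-1})^{2/3}$ and apply H\"older's inequality on $\Gamma_t$. By (\ref{wind}) and (\ref{far}),
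$$\big(2\pi n(t)\big)^{3/2}\leq\Big(\int_{\Gamma_t}\rho^2d\varphi\Big)^{1/2}\int_{\Gamma_t}\frac{d\varphi}{\rho}\;\leq\;\pi\sqrt{2dd'}\int_{\Gamma_t}\frac{d\varphi}{\rho}.$$
Integrating over $t$ and using (\ref{near}), we obtain
$$\int n(t)\,dt\;\leq\;\int n(t)^{3/2}dt\;\leq\;\frac{8\sqrt2\,\pi^2dd'}{(2\pi)^{3/2}}=4\sqrt\pi\,dd' .$$
This completes the proof of Proposition \ref{key}. \qed

\section{The proofs of Theorem \ref{main}, Corollary \ref{diam} and Theorem \ref{mahler}}

Fix a basis $\mu,\lambda$ of $H_1(\partial M)$. For a representation of $\pi_1(M)$, let $m$ and $l$ be the eigenvalues of $\mu$ and $\lambda$ on a common eigenvector. We use the following facts about volume, for which see \cite[\S 4.5]{CCGLS}, \cite[\S 2.5]{Du}, \cite{Fr} and \cite{BBI}.
\begin{itemize}
\item[(V1)] The function $\vol$ is continuous on the character variety. Along any curve of characters, away from finitely many points,
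$$d\,\vol=\pm\tfrac12\,\eta(m^2,l^2)=\pm2\,\eta(m,l).$$
The form $\eta(m,l)$ is exact on the normalisation of each component of the curve defined by the $A$-polynomial. (This last assertion does not require $M$ to be hyperbolic.)
\item[(V2)] We have $\vol(\bar\chi)=-\vol(\chi)$. Real characters and reducible characters have volume zero.
\item[(V3)] A representation which sends $\alpha$ to $\pm I$ has the same volume as the induced $PSL_2(\mathbb C)$-representation of $\pi_1(M(\alpha))$. This volume is zero if $M(\alpha)$ has Gromov norm zero, and so if $M(\alpha)$ is Seifert fibred.
\end{itemize}

\noindent{\bf Proof of Theorem \ref{main}.} Let $Z$ be the smooth projective curve with function field $\mathbb C(X_0)(m)$. It has degree $e\leq2$ over $X_0$. The function $l$ also lies in this field, because
$$(m-m^{-1})(l-l^{-1})=2\chi(\mu\lambda)-\chi(\mu)\chi(\lambda).$$
For $\gamma=p\mu+q\lambda$ put $z_\gamma=(m^pl^q)^2$. Then $f_\gamma=z_\gamma+z_\gamma^{-1}-2$. Comparing degrees on $Z$ gives $2\deg z_\gamma=e\|\gamma\|$, so
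\begin{equation}\label{deg}
\deg z_\gamma\leq\|\gamma\| .
\end{equation}
By (V1), away from finitely many points of $Z$,
$$\eta(z_\alpha,z_\beta)=\pm\Delta(\alpha,\beta)\,\eta(m^2,l^2)=\pm2\Delta(\alpha,\beta)\,d\,\vol .$$
Hence $\eta(z_\alpha,z_\beta)$ has no periods on the complement of the zeros and poles of $z_\alpha$ and $z_\beta$. It has a primitive $V$ there which, by continuity, equals $\pm2\Delta(\alpha,\beta)\,\vol$ at every point of $Z$ over $X_0$. Proposition \ref{key} and (\ref{deg}) give
$$2\Delta(\alpha,\beta)\,|\vol(\chi)-\vol(\chi')|\leq4\sqrt\pi\,\|\alpha\|\,\|\beta\| .$$
For the second assertion take $\chi=\chi_0$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{diam}.} By \cite[\S 1.4]{CGLS}, there are boundary slopes $\beta_i$ and positive constants $c_i$ such that $\|\gamma\|=\sum c_i\Delta(\gamma,\beta_i)$ for every slope $\gamma$. Let $\beta$ be the rational number midway between the largest and smallest boundary slopes. Then
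$$\frac{\|\beta\|}{\Delta(\mu,\beta)}=\sum c_i\,\Delta(\mu,\beta_i)\,|\beta-\beta_i|\;\leq\;\frac D2\,\|\mu\| .$$
Apply Theorem \ref{main} to $\mu$ and $\beta$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{mahler}.} Cooper and Long \cite{CL} proved that the coefficients of an $A$-polynomial at the vertices of its Newton polygon are $\pm1$. The same is then true of its factors over $\mathbb Z$. So, up to a monomial, $P=\pm\prod P_i$, where each $P_i$ is irreducible over $\mathbb C$ and is monic for the lexicographic order which compares powers of $l$ first.

Let $E_i$ be the smooth projective model of $\{P_i=0\}$. By (V1), $\eta(m,l)=dV_i$ on $E_i$ away from the zeros and poles of $m$ and $l$. Let $n_i(t)$ be the counting function of Proposition \ref{key} for the pair $(m,l)$. We claim that
\begin{equation}\label{jensen}
2\pi\,{\rm m}(P_i)=\int n_i(t)\,dt .
\end{equation}
If $P_i$ is $m-c$ or $l-c$, then exactness forces $|c|=1$, and both sides are zero. Otherwise let $p(m)$ be the coefficient of the highest power of $l$ in $P_i$. It is monic. If $c\neq0$ is a root of $p$, then $E_i$ has a point at which $m=c$ and $l$ has a pole. The period of $\eta(m,l)$ around that point is a non-zero multiple of $\log|c|$, so $|c|=1$. Thus ${\rm m}(p)=0$, and Jensen's formula gives
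$$2\pi\,{\rm m}(P_i)=\int_{\{|m|=1<|l|\}}\log|l|\;|d\arg m|=\int_{\{|m|=1<|l|\}}|dV_i| .$$
The last integral is the right-hand side of (\ref{jensen}), which proves the claim.

For a primitive vector $\gamma=(p,q)$, let $w_i(\gamma)$ be the degree of $m^pl^q$ on $E_i$. It equals the length of the image of ${\cal N}(P_i)$ under the linear function $\det(\gamma,\cdot)$. Hence $w(\gamma)=\sum w_i(\gamma)$ is the corresponding length for ${\cal N}(P)$.

Take independent primitive vectors $\alpha,\beta$, put $\Delta=|\det(\alpha,\beta)|$, and apply Proposition \ref{key} to the two corresponding monomials. Their form $\eta$ has primitive $\pm\Delta V_i$. By (\ref{wind}), the counting function is the absolute value of the total winding number of a level set about the origin, and this is unaffected by a linear change of the coordinates $(\log|m|,\log|l|)$. Therefore
$$\Delta\int n_i(t)\,dt\leq4\sqrt\pi\,w_i(\alpha)w_i(\beta).$$
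Summing over $i$ and using (\ref{jensen}), we get
$$2\pi\,{\rm m}(P)\leq4\sqrt\pi\;\frac{w(\alpha)w(\beta)}{\Delta}.$$
The fraction on the right is the area of the smallest parallelogram which contains ${\cal N}(P)$ and has sides parallel to $\alpha$ and $\beta$. Every convex polygon lies in a parallelogram of at most twice its area, and the directions of the sides can be approximated by rational directions. This proves the inequality.

If $P$ has degree at most $d$ in each variable, then by \cite{Ma} its coefficients have absolute value at most $4^d\exp {\rm m}(P)\leq4^d\exp(4d^2/\sqrt\pi)$. They are integers, so there are only finitely many possibilities for $P$. \qed

\section{The proofs of Theorems \ref{knots} and \ref{finite}}

Let $Z$ be as in the proof of Theorem \ref{main}. The pair $(m,l)$ maps $Z$ onto a component of the curve defined by the $A$-polynomial. Let $E$ be the smooth projective model of this component, and let $V_E$ be a primitive of $\eta(m,l)$ on $E$. No non-trivial monomial in $m$ and $l$ is constant on $E$, since $\|\cdot\|$ is a norm. By (V1), if points of $Z$ over $\chi$ and $\chi'$ map to $u,u'\in E$, then
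\begin{equation}\label{diff}
|\vol(\chi)-\vol(\chi')|=2\,|V_E(u)-V_E(u')| .
\end{equation}
Points over $\chi_0$ and $\bar\chi_0$ map to the finite subset of $E$ on which $m^2=l^2=1$.

In both proofs we show that $\Vol(M)$ lies in a finite set. This suffices, since only finitely many hyperbolic $3$-manifolds have a given volume, by the theorem of J\o rgensen and Thurston \cite[Chapters 5 and 6]{Th}.

\medskip
\noindent{\bf Proof of Theorem \ref{knots}.} By Theorem \ref{mahler} there are only finitely many possibilities for $E$, so we may fix one. If $\bar\chi_0\in X_0$, then (\ref{diff}) and (V2) give finitely many possibilities for $2\Vol(M)$. A reducible character has volume zero and gives a point of the finite subset of $E$ on which $l=1$, so the same conclusion holds if $X_0$ contains one.

Finally, a real character has volume zero and gives a point of $E$ at which $m$ and $l$ are either both real or both of modulus one. Such points form a semi-algebraic set, which has finitely many components. The form $\eta(m,l)$ vanishes along every arc in this set, so $V_E$ takes only finitely many values on it. Again (\ref{diff}) leaves finitely many possibilities for $\Vol(M)$.

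Thus there are finitely many possible exteriors, and hence finitely many knots by \cite{GL}. \qed

\medskip
Let $s$ be the least norm of a non-zero element of $H_1(\partial M)$. By a {\it non-Haken} manifold we mean an irreducible one which contains no closed two-sided incompressible surface. The following lemma is an application of the argument of \cite{CGLS}.

\begin{lemma}\label{jump}
Suppose that $M(\alpha)$ and $M(\beta)$ are non-Haken Seifert manifolds and that $\Delta(\alpha,\beta)\geq2$. Then neither $\alpha$ nor $\beta$ is a boundary slope. Moreover, $X_0$ contains the character of a representation which sends $\alpha$ or $\beta$ to $\pm I$, and this character has volume zero.
\end{lemma}

\pf The first Betti number of $M$ is $1$. If $\alpha$ were a boundary slope, then by Theorem 2.0.3 of \cite{CGLS} either $M(\alpha)$ would be Haken or reducible, or $M(\beta)$ would contain an incompressible surface. The same reasoning applies to $\beta$.

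The ball of radius $s$ is a balanced convex polygon with no non-zero lattice point in its interior, so its area is at most $4$. Its vertices lie on the rays of boundary slopes \cite[Proposition 1.1.2]{CGLS}. If $\|\alpha\|=\|\beta\|=s$, the ball would properly contain the parallelogram with vertices $\pm\alpha,\pm\beta$, whose area is $2\Delta(\alpha,\beta)\geq4$. So we may assume that $\|\alpha\|>s=\|\gamma\|$ for some non-zero $\gamma$.

Then $f_\alpha$ vanishes to higher order than $f_\gamma$ at some point of the smooth projective model of $X_0$. This point is not ideal, since otherwise $M(\alpha)$ would contain an incompressible surface \cite[Proposition 1.6.1]{CGLS}. By Proposition 1.5.2 of \cite{CGLS}, it lies over the character of a representation which sends $\alpha$ to $\pm I$. The volume is zero by (V3). \qed

\medskip
\noindent{\bf Proof of Theorem \ref{finite}.} Let $X_1$ be the union of the conjugates of $X_0$ under ${\rm Aut}(\mathbb C)$. Let $\|\cdot\|_1$ be the sum of the norms of these curves, and let $s_1$ be its least value on a non-zero class.

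Boyer and Zhang showed that there is an absolute constant $k$ such that
$$\|\alpha\|_1\leq s_1+k$$
whenever $\alpha$ is a finite filling slope of tetrahedral, octahedral or icosahedral type which is not a boundary slope; see \cite[\S\S 4--5]{BZ1} and \cite[\S 3]{BZ2}. The reason is that the excess of $\|\alpha\|_1$ over $s_1$ comes from representations of $\pi_1(M(\alpha))$ with non-cyclic image in $PSL_2(\mathbb C)$. These give a bounded number of characters. Each is a simple point of the character variety of $M$, at which $f_\alpha$ vanishes to order at most two. By Lemma \ref{jump}, the estimate applies to both of our slopes.

Since $\Delta(\alpha,\beta)=3$, we can choose the sign of $\beta$ so that $\delta=(\alpha+\beta)/3$ lies in $H_1(\partial M)$. Then
$$s_1\leq\|\delta\|_1\leq\tfrac23(s_1+k).$$
It follows that $s_1\leq2k$, and that each of $\alpha$, $\beta$ and $\delta$ has norm $\|\cdot\|_1$ at most $3k$. Lemma \ref{jump} and Theorem \ref{main} now give the uniform bound $\Vol(M)\leq6\sqrt\pi\,k^2$.

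To obtain finiteness, use the basis $\delta,\alpha$ of $H_1(\partial M)$. The eigenvalue curve of $X_1$ is defined over $\mathbb Q$, so it is the zero set of a factor over $\mathbb Z$ of the $A$-polynomial. By (\ref{deg}), applied to each conjugate of $X_0$, this factor has degree at most $3k$ in each variable. Theorem \ref{mahler} leaves finitely many possibilities for the factor, and so for its component $E$.

In our basis $\beta=3\delta-\alpha$. The character of volume zero provided by Lemma \ref{jump} therefore gives a point of $E$ at which $l^2=1$ or $m^6=l^2$, and there are only finitely many such points. By (\ref{diff}), $\Vol(M)$ lies in a finite set. \qed

{\small
\begin{thebibliography}{CCGLS}

\bibitem[Bo]{Bo} D. Boyd, {\it Mahler's measure and invariants of hyperbolic manifolds}, in Number Theory for the Millennium I, A K Peters, 2002, 127--143.

\bibitem[BCSZ]{BCSZ} S. Boyer, M. Culler, P. Shalen and X. Zhang, {\it Characteristic subsurfaces, character varieties and Dehn fillings}, Geom. Topol. 12 (2008), 233--297.

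\bibitem[BGZ]{BGZ} S. Boyer, C. McA. Gordon and X. Zhang, {\it Reducible and finite Dehn fillings}, arXiv:0710.3786.

\bibitem[BZ1]{BZ1} S. Boyer and X. Zhang, {\it Finite Dehn surgery on knots}, J. Amer. Math. Soc. 9 (1996), 1005--1050.

\bibitem[BZ2]{BZ2} S. Boyer and X. Zhang, {\it A proof of the finite filling conjecture}, J. Differential Geom. 59 (2001), 87--176.

\bibitem[BBI]{BBI} M. Bucher, M. Burger and A. Iozzi, {\it Integrality of volumes of representations}, Math. Ann. 381 (2021).

\bibitem[CRS]{CRS} T. Chinburg, A. Reid and M. Stover, {\it Azumaya algebras and canonical components}, Int. Math. Res. Not. (2022).

\bibitem[CCGLS]{CCGLS} D. Cooper, M. Culler, H. Gillet, D. Long and P. Shalen, {\it Plane curves associated to character varieties of $3$-manifolds}, Invent. Math. 118 (1994), 47--84.

\bibitem[CL]{CL} D. Cooper and D. Long, {\it The $A$-polynomial has ones in the corners}, Bull. London Math. Soc. 29 (1997), 231--238.

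\bibitem[CGLS]{CGLS} M. Culler, C. McA. Gordon, J. Luecke and P. Shalen, {\it Dehn surgery on knots}, Ann. of Math. 125 (1987), 237--300.

\bibitem[Du]{Du} N. Dunfield, {\it Cyclic surgery, degrees of maps of character curves, and volume rigidity for hyperbolic manifolds}, Invent. Math. 136 (1999), 623--657.

\bibitem[Fr]{Fr} S. Francaviglia, {\it Hyperbolic volume of representations of fundamental groups of cusped $3$-manifolds}, Int. Math. Res. Not. (2004), 425--459.

\bibitem[GL]{GL} C. McA. Gordon and J. Luecke, {\it Knots are determined by their complements}, J. Amer. Math. Soc. 2 (1989), 371--415.

\bibitem[GM]{GM} A. Guilloux and J. March\'e, {\it Volume function and Mahler measure of exact polynomials}, Compos. Math. 157 (2021), 809--834.

\bibitem[Ic]{Ic} K. Ichihara, {\it Euclidean lengths and the Culler-Shalen norms of slopes}, preprint.

\bibitem[Ma]{Ma} K. Mahler, {\it On some inequalities for polynomials in several variables}, J. London Math. Soc. 37 (1962), 341--344.

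\bibitem[MR]{MR} G. Mikhalkin and H. Rullg\aa rd, {\it Amoebas of maximal area}, Int. Math. Res. Not. (2001), 441--451.

\bibitem[NR]{NR} W. Neumann and A. Reid, {\it Rigidity of cusps in deformations of hyperbolic $3$-orbifolds}, Math. Ann. 295 (1993), 223--237.

\bibitem[PR]{PR} M. Passare and H. Rullg\aa rd, {\it Amoebas, Monge-Amp\`ere measures, and triangulations of the Newton polytope}, Duke Math. J. 121 (2004), 481--507.

\bibitem[Th]{Th} W. Thurston, {\it The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[To]{To} P. Topping, {\it The optimal constant in Wente's $L^\infty$ estimate}, Comment. Math. Helv. 72 (1997), 316--328.

\end{thebibliography}}

\end{document}
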